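\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[subsection]
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A logarithmic threshold in the large-scale classification of lamplighter and Baumslag--Solitar groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify lamplighter groups, solvable Baumslag--Solitar groups, Diestel--Leader graphs and the three-dimensional Sol geometries up to sublinear bilipschitz equivalence, for every admissible error function. Any two lamplighter groups are equivalent with error $O(\log r)$, and so are any two groups $BS(1,n)$, $n\geq2$. No smaller error is possible unless the two groups are quasi-isometric.
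\end{abstract}

\tableofcontents

\section{Introduction}

Call a function $u:[0,\infty)\to[1,\infty)$ \emph{admissible} if it is nondecreasing, $u(r)=o(r)$ and $u(2r)=O(u(r))$. A map $f:X\to Y$ of pointed metric spaces is an \emph{$O(u)$-equivalence} if, for some constants $K$ and $c$,
\[ \frac1K\, d(p,q)-c\,u(|p|+|q|)\leq d(f(p),f(q))\leq K\,d(p,q)+c\,u(|p|+|q|) \]
and $d(y,f(X))\leq c\,u(|y|)$ for all $y\in Y$. Here $|\cdot|$ is the distance to the base point. For $u=1$ these maps are the quasi-isometries. In general they are the sublinear bilipschitz equivalences of Cornulier \cite{C2,C3}.

The associated classification problem is to find, for two given groups, all $u$ for which they are $O(u)$-equivalent. Cornulier raises it in \cite{C3} for a nilpotent group and its Carnot group. Shchur \cite{S} studies the related problem of how quasi-isometry constants must grow on balls of increasing radius. Obstructions to sublinear equivalence have been found for Heintze groups by Pallier \cite{P}, and for products and further solvable Lie groups by Grayevsky and Pallier \cite{GP}.

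We solve the problem for the basic solvable groups of exponential growth. For them the case $u=1$ is known. Farb and Mosher \cite{FM}, with an appendix by Cooper, showed that $BS(1,m)$ and $BS(1,n)$ are quasi-isometric exactly when $m$ and $n$ have a common power. Eskin, Fisher and Whyte \cite{EFW1,EFW2} proved the same criterion for lamplighter groups and classified the Diestel--Leader graphs. Asymptotic cones give little help with other $u$, since even Sol and the lamplighter groups have the same cones \cite{C1}. Cornulier separated those two by a filling invariant \cite{C3}.

It turns out that the arithmetic condition in these theorems disappears at one precise size of error.

\begin{corollary}\label{groups}
Let $m,n\geq2$ and let $u$ be admissible. The following are equivalent.
\begin{enumerate}
\item $(\Z/m)\wr\Z$ and $(\Z/n)\wr\Z$ are $O(u)$-equivalent.
\item $BS(1,m)$ and $BS(1,n)$ are $O(u)$-equivalent.
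\item $m$ and $n$ have a common power, or $\log r=O(u(r))$.
\end{enumerate}
No two of $(\Z/m)\wr\Z$, $BS(1,n)$ and Sol are $O(u)$-equivalent.
\end{corollary}

\begin{corollary}\label{graphs}
Let $m\geq n\geq2$ and $m'\geq n'\geq2$. The graphs $DL(m,n)$ and $DL(m',n')$ are $O(u)$-equivalent if and only if
\[ \frac{\log m}{\log m'}=\frac{\log n}{\log n'} \]
and either this number is rational or $\log r=O(u(r))$.
\end{corollary}

It was proved in \cite{EFW1}, confirming a conjecture of Diestel and Leader \cite{DL}, that $DL(m,n)$ with $m\neq n$ is not quasi-isometric to a Cayley graph. We obtain a version of this on a single ball, uniform over all groups and all finite generating sets. In particular these graphs are not sublinearly equivalent to any finitely generated group (Theorem \ref{cayley}).

\medskip

We now state the main result. Each space above is quasi-isometric to a space $X=X(E,F;1,\beta)$, where $0<\beta\leq1$ and each of the two \emph{boundaries} $E,F$ is either $\R$ or an $m$-adic space $\Q_m$ (see section \ref{geometry}). Let $X'=X(E',F';1,\beta')$ be another such space. A \emph{pairing} matches $E$ with $E'$ and $F$ with $F'$. When $\beta=\beta'=1$, it may instead match $E$ with $F'$ and $F$ with $E'$. We call $X$ and $X'$ \emph{alike} if $\beta=\beta'$ and some pairing never matches $\R$ with a space $\Q_m$. They are \emph{commensurate} if this pairing can moreover be chosen to match $\Q_m$ with $\Q_{m'}$ only when $m$ and $m'$ have a common power.

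For $K,C\geq1$, a \emph{$(K,C)$-equivalence on $B(o,R)$} is a map $f$ from this ball to a metric space such that
\[ \frac1K\, d(p,q)-C\leq d(f(p),f(q))\leq K\,d(p,q)+C \]
and every point of $B(f(o),R/K)$ is within $C$ of the image. Let $\Delta_K(R)$ be the infimum of the $C\geq1$ for which there is a $(K,C)$-equivalence from a ball of radius $R$ in $X$ to $X'$.

\begin{theorem}\label{main}
Let $X,X'$ be as above and let $K\geq2$. As $R\to\infty$,
\begin{enumerate}
\item $\Delta_K(R)$ is bounded if $X$ and $X'$ are commensurate;
\item $\Delta_K(R)\asymp\log R$ if they are alike but not commensurate;
\item $\Delta_K(R)\asymp R$ if they are not alike.
\end{enumerate}
For admissible $u$, the two spaces are $O(u)$-equivalent if and only if they are commensurate, or they are alike and $\log r=O(u(r))$.
\end{theorem}

\subsection{Proof outline}

Most of the work goes into showing that a $(K,C)$-equivalence on one ball respects height, with an error linear in $C$ (Theorem \ref{window}). For global quasi-isometries, height rigidity is due to \cite{FM,EFW1,EFW2}. Ferragut \cite{F2} extended it to horospherical products whose factors have different growth rates. Our $C$ is unbounded, so volume may be distorted by a factor $e^{O(C)}$, and a property of most points of $X$ says nothing about most points of $X'$.

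We use the boxes of \cite{EFW1}, and the pigeonhole over scales that underlies its coarse differentiation. We apply the pigeonhole to the largest mean speed of the image of a random vertical geodesic. A box that nearly attains this speed is rigid at every one of its points. Counting then identifies the speed and shows that every box nearly attains it.

Height rigidity reduces the problem to maps between boundaries. The logarithmic lower bound is a quantitative form of Cooper's theorem on bilipschitz maps $\Q_m\to\Q_{m'}$ \cite{FM}. We keep his divisibility argument and combine it with a martingale estimate. The upper bound is a back-and-forth construction. For $m$-adic spaces it sharpens the theorem of Xi \cite{Xi} that self-similar Cantor sets of equal dimension are quasi-Lipschitz equivalent. None of these earlier theorems is assumed below.

\section{Preliminaries}

This section introduces the model spaces and three elementary lemmas about them. The lemmas are proved in the Appendix.

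\subsection{Geometry of horocyclic products}\label{geometry}

\head{Boundaries} For $m\geq2$, let $\Q_m$ be the group of sequences $(x_i)_{i\in\Z}$ in $\Z/m$ that vanish for all sufficiently negative $i$. Put $|x|=m^{-k}$, where $k$ is the first index with $x_k\neq0$. We write $\mu$ for Lebesgue measure on $\R$, and for the Haar measure on $\Q_m$ that gives a closed ball of radius $m^k$ measure $m^k$.

\head{The spaces} Let $E,F$ be boundaries and $\alpha,\beta>0$. For $x,x'\in E$ and $y,y'\in F$ set
\[ \la x,x'\ra=-\alpha^{-1}\log|x-x'|,\qquad \la y,y'\ra=-\beta^{-1}\log|y-y'|. \]
The space $X(E,F;\alpha,\beta)$ is $E\times F\times\R$, with \emph{height} $h(x,y,t)=t$. The \emph{window} of $p=(x,y,t)$ and $q=(x',y',t')$ is the interval $W(p,q)=[a(p,q),b(p,q)]$, where
\[ a(p,q)=\min\{t,t',\la x,x'\ra\},\qquad b(p,q)=\max\{t,t',-\la y,y'\ra\}. \]
We let $d(p,q)$ be its length. We have $\la x,x''\ra\geq\min\{\la x,x'\ra,\la x',x''\ra\}-O(1)$, and likewise in $F$. So $W(p,p'')$ lies within $O(1)$ of $W(p,p')\cup W(p',p'')$. Hence $d$ is within an additive constant of a metric, and we treat it as the distance. Also, moving $q$ by $D$ moves the ends of $W(p,q)$ by at most $D+O(1)$.

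In a horocyclic product of two spaces, each a regular tree or a hyperbolic plane, the path distance is $2d(p,q)-|h(p)-h(q)|$ up to an additive constant \cite{F1}. This quantity lies between $d$ and $2d$. We thus have the following standard quasi-isometries (see \cite{FM,EFW1,EFW2}):
\begin{align*}
DL(m,n)&\sim X(\Q_m,\Q_n;\log m,\log n), & (\Z/m)\wr\Z&\sim DL(m,m),\\
BS(1,n)&\sim X(\Q_n,\R;\log n,\log n), & \mathrm{Sol}(\alpha,\beta)&\sim X(\R,\R;\alpha,\beta).
\end{align*}
Here $\mathrm{Sol}(\alpha,\beta)$ is $\R^3$ with the metric $e^{2\alpha t}dx^2+e^{-2\beta t}dy^2+dt^2$, and Sol is $\mathrm{Sol}(1,1)$.

The \emph{flip} $(x,y,t)\mapsto(y,x,-t)$ is an isometry onto $X(F,E;\beta,\alpha)$. Multiplying $\alpha$ and $\beta$ by a common factor only rescales the space. We may therefore arrange that $\alpha=1\geq\beta$, and we then call the space \emph{normalized}.

Translations of $E$ and $F$ are isometries. For any $\tau$, we can raise heights by $\tau$ while rescaling $E$ and $F$ by factors comparable to $e^{-\alpha\tau}$ and $e^{\beta\tau}$. This shifts the ends of all windows by $\tau+O(1)$. So we may always take $o=(0,0,0)$.

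\subsection{Notations}

Implied constants depend only on $K$ and the two model spaces, unless we say otherwise. In particular they never depend on $C$ or $R$.

\head{Cells, boxes and families} Fix a dyadic grid in each real boundary. The \emph{cells of $E$ at height $t$} are the largest dyadic intervals, or the largest $m$-adic balls, of diameter at most $e^{-\alpha t}$. The cells of $F$ at height $t$ are defined in the same way with $e^{\beta t}$. As $t$ increases, the cells of $E$ subdivide and those of $F$ merge. Two points with the same height and the same two cells are at distance zero.

A \emph{box of height $r$} is a set $Q=U\times V\times[t,t+r]$, where $U$ is a cell of $E$ at height $t$ and $V$ is a cell of $F$ at height $t+r$. Its \emph{lines} are the segments $\{(x,y)\}\times[t,t+r]$, and we name a line by the pair $(x,y)$. A \emph{center} of $Q$ is a point of $Q$ at height $t+r/2$ whose real boundary coordinates, if any, are the midpoints of $U$ or $V$. For large $r$, the ball of radius $r/3$ about a center lies in $Q$.

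An \emph{ascending family} in $Q$ is the random line $(x,y)$ with $y\in V$ fixed and $x$ uniform in $U$. A \emph{descending family} has $x\in U$ fixed and $y$ uniform in $V$. Given the cell of $x$ at height $s$, the part of an ascending family between heights $s$ and $s'>s$ is an ascending family in a sub-box. The symmetric statement holds for descending families.

\begin{lemma}\label{chain}
Let $p_i=(x_i,y_i,t_i)$, $0\leq i\leq N$, satisfy $d(p_i,p_{i+1})\leq D$. Then
\[ |x_0-x_N|\leq\sum_{i<N}e^{\alpha(D-t_i)},\qquad |y_0-y_N|\leq\sum_{i<N}e^{\beta(D+t_i)}. \]
In particular $W(p_0,p_N)$ lies within $D+O(\log(N+1))$ of $[\min t_i,\max t_i]$.
\end{lemma}

\begin{lemma}\label{cover}
Fix a point $p$ and numbers $a\leq s\leq b$. The points $q$ with $|h(q)-s|\leq1$ and $W(p,q)\subset[a,b]$ can be covered by $O(e^{\alpha(s-a)+\beta(b-s)})$ sets of diameter $O(1)$.
\end{lemma}

For $\ell,D\geq0$ put
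\[ S(p,\ell,D)=\{q:\ |h(q)-h(p)|\leq D,\ \ W(p,q)\subset[h(p)-\ell-D,\ h(p)+D]\}. \]

\begin{lemma}\label{count}
Let $D\geq1$. Suppose that a map $g$ sends $S(p,\ell,0)\subset X(E,F;\alpha,\beta)$ into $S(p',\ell',D)\subset X(E',F';\alpha',\beta')$, and that $d(g(q),g(q'))\geq d(q,q')/K-D$. Then $\alpha\ell\leq\alpha'\ell'+O(D)$.
\end{lemma}

\head{The map} In sections \ref{vertical} and \ref{inside}, $f$ is a $(K,C)$-equivalence from $B(o,R)\subset X$ to $X'$. We write
\[ f=(\xi,\eta,\varphi),\qquad R_1=R/(10K^2). \]
After moving $f$ by at most $C$ and multiplying $C$ by a constant, we may assume that $f(x,y,t)$ depends only on $t$ and on the cells of $x$ and $y$ at height $t$.

For $q\in B(f(o),R/K)$ choose $g(q)\in B(o,R)$ with $d(f(g(q)),q)\leq C$. This \emph{coarse inverse} satisfies the same two inequalities as $f$, with $O(C)$ in place of $C$. Moreover $d(g(f(p)),p)=O(C)$ wherever the left side is defined. So if $R/C$ is large, $g$ is a $(4K,O(C))$-equivalence on $B(f(o),R/K)$.

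\section{Vertical geodesics}\label{vertical}

In this section we show that $f$ respects height on each box, up to a small fraction of the height of the box.

\begin{theorem}\label{affine}
Let $X,X'$ be normalized. For every sufficiently small $\delta>0$ there is $A_0$, depending only on $\delta,K,X,X'$, with the following property. On each box $Q\subset B(o,R_1)$ of height $r\geq A_0C$,
\[ \varphi=\pm h+c_Q+O(\delta r), \]
where the sign and $c_Q$ depend on $Q$, and the implied constant does not depend on $\delta$. If such a box exists then $\beta=\beta'$. The minus sign occurs only when $\beta=1$.
\end{theorem}

All boxes in this section lie in $B(o,R_1)$. The \emph{span} of a vertical segment is $\sup\varphi-\inf\varphi$ on it. Span is subadditive under concatenation. The \emph{speed} of a family in a box of height $r$ is its expected span divided by $r$.

Consider a path made of at most two vertical segments of length at most $r$, where $r\geq2$, and a bounded number of jumps of length zero. Sampling it at unit steps and applying Lemma \ref{chain} to the images gives:
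\begin{equation}\label{path}
\parbox{0.85\textwidth}{the window of the images of its two ends lies within $O(C+\log r)$ of $[\inf\varphi,\sup\varphi]$, where the infimum and supremum are taken over the path.}
\end{equation}

\subsection{A lower bound on speed}

\begin{lemma}\label{lower}
Let $X,X'$ be normalized. Every ascending family in a box of height $r\geq2$ has speed at least $1-O((C+\log r)/r)$.
\end{lemma}

\begin{proof}
The bottom ends of the lines of the family have a common image $q_0$. Let $0\leq k\leq r$. If a line has span at most $k$, then by (\ref{path}) its top end maps into $B(q_0,k')$, where $k'=k+O(C+\log r)$.

Apply Lemma \ref{cover} with integer values of $a$ and $s$, and $b=a+k'+1$. Since $\beta'\leq\alpha'=1$, the ball $B(q_0,k')$ is covered by $O((k'+1)^2e^{k'})$ sets of diameter $O(1)$. The top ends that map into any one of these sets are within $O(C)$ of each other, so they have total probability at most $e^{-r+O(C)}$. Hence
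\[ \mathbb P(\text{span}\leq k)\leq e^{k-r+O(C+\log r)}. \]
It follows that the span is at least $r-O(C+\log r)$ with probability at least $1-1/r$.
\end{proof}

\subsection{Families of maximal speed}

The two lemmas of this subsection do not require the spaces to be normalized. We are therefore free to flip either space in their proofs.

\begin{lemma}\label{extremal}
Let $\delta$ be small, let $M\geq\delta^{-3}$ be an integer, and let $1/2\leq\lambda\leq K+1$. Let $Q$ be a box of height $r\geq2$ with $C+\log r\leq r/M$. Suppose that
\begin{enumerate}
\item every family in every sub-box of $Q$ of height $r/M$ has speed at most $\lambda$;
\item some family in $Q$ has speed at least $\lambda-2\delta$.
\end{enumerate}
Then $\varphi=\pm\lambda h+c+O(\delta r)$ on all of $Q$, for one sign and one constant $c$.
\end{lemma}

\begin{proof}
To simplify notation, measure heights from the bottom of the box, so that $Q=U\times V\times[0,r]$. Call a vertical segment \emph{slow} if any two of its points satisfy
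\[ |\varphi(p)-\varphi(q)|\leq\lambda|h(p)-h(q)|+3\delta r. \]

\head{Step 1: most lines are slow.} Take any family in any sub-box of $Q$, including $Q$ itself. Starting from the end that its lines have in common, cut the random line into at most $M$ pieces of length $r/M$ and a shorter remainder. The span $D_i$ of the $i$th piece is at most $(K+1)r/M$. By (i), its expectation $D_i'$, given the cells at the start of that piece, is at most $\lambda r/M$.

The partial sums of $D_i-D_i'$ form a martingale. By Kolmogorov's inequality they all have absolute value at most $\delta r$, except with probability $(K+1)^2/(M\delta^2)=O(\delta)$. Outside this event the line is slow, because the two incomplete pieces at the ends of a subsegment contribute at most $2(K+1)r/M\leq\delta r$.

\head{Step 2: many lines are straight.} After flipping $X$ if necessary, the family in (ii) is the ascending family at some $y\in V$. The quantity $(\lambda+3\delta)r-\text{span}$ has mean at most $5\delta r$. It is nonnegative on slow lines and is always at least $-(K+1)r$. By Step 1 and Markov's inequality, with probability at least $0.9$ the line is slow and has span $\lambda r-O(\delta r)$.

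On such a line, two points where $\varphi$ is nearly extreme must be within $O(\delta r)$ of opposite ends. So $\varphi$ changes by $\pm\lambda r+O(\delta r)$ from bottom to top, and slowness then determines the intermediate values. Flip $X'$ if necessary, and measure $\varphi$ from its value at the common bottom end. We obtain a set $G\subset U$ of relative measure at least $0.4$ such that
\begin{equation}\label{straight}
\varphi(x,y,s)=\lambda s+O(\delta r)\qquad(x\in G,\ 0\leq s\leq r).
\end{equation}

\head{Step 3: the bottom.} We deduce from (\ref{straight}) that $\varphi=O(\delta r)$ on the whole bottom of $Q$. Fix any $y'\in V$. The $x\in G$ for which the line $(x,y')$ is slow have relative measure at least $0.3$. Choose two of them, $x_1$ and $x_2$, at a distance comparable to the diameter of $U$. Put
\[ s=\Lambda\delta r,\qquad p_i=(x_i,y,s),\qquad P_i=(x_i,y,r), \]
where $\Lambda$ is a large constant. Then $d(p_1,p_2)=s-O(1)$.

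Apply (\ref{path}) and (\ref{straight}) to the path from $p_1$ down to the bottom and up to $p_2$, and to the segments from $p_i$ to $P_i$. With constants independent of $\Lambda$, we get
\[ b(f(p_1),f(p_2))\leq\lambda s+O(\delta r),\qquad \la\xi(p_i),\xi(P_i)\ra\geq\lambda s-O(\delta r). \]
Suppose that $\la\xi(P_1),\xi(P_2)\ra\geq\lambda s$. Then $\la\xi(p_1),\xi(p_2)\ra\geq\lambda s-O(\delta r)$. Since $\varphi(p_i)=\lambda s+O(\delta r)$, it follows that $d(f(p_1),f(p_2))=O(\delta r)$. For large $\Lambda$ this contradicts the lower bound $s/K-O(C)$. We fix such a $\Lambda$; as $\delta$ is small, $s<r$. Thus
\[ a(f(P_1),f(P_2))\leq\lambda s=O(\delta r). \]

The lines $(x_1,y')$ and $(x_2,y')$, joined at the bottom, form a path whose ends also map to $f(P_1)$ and $f(P_2)$. By (\ref{path}), one of the two lines contains a point where $\varphi\leq O(\delta r)$. This line is slow, and $\varphi=\lambda r+O(\delta r)$ at its top. So the point has height $O(\delta r)$, and $\varphi=O(\delta r)$ at the bottom end. As $y'$ was arbitrary, $\varphi=O(\delta r)$ on the bottom of $Q$.

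\head{Step 4: the top and the interior.} Fix $x\in G$. Every line of the descending family at $x$ has $\varphi=\lambda r+O(\delta r)$ at the top and $\varphi=O(\delta r)$ at the bottom. Its slow lines therefore satisfy $\varphi=\lambda h+O(\delta r)$ throughout. Step 3, with both spaces flipped, now gives $\varphi=\lambda r+O(\delta r)$ on the whole top of $Q$.

Finally let $p\in Q$ have height $s$. By Step 1, there is a slow segment from a point with the same image as $p$ to the top of $Q$, and another from such a point to the bottom. The first gives $\varphi(p)\geq\lambda s-O(\delta r)$. The second gives $\varphi(p)\leq\lambda s+O(\delta r)$.
\end{proof}

\begin{lemma}\label{slope}
Let $\delta$ be small and $1/2\leq\lambda\leq K+1$. Suppose that $\varphi=\lambda h+c+O(\delta r)$ on a box $Q$ of height $r\geq2$, where $C+\log r\leq\delta r$. Then
\[ \lambda\alpha'=\alpha+O(\delta),\qquad \lambda\beta'=\beta+O(\delta). \]
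\end{lemma}

\begin{proof}
Let $p_0$ be a center of $Q$ and $\ell=r/4$. Each point of $S(p_0,\ell,0)$ is reached from $p_0$ by descending $\ell$, making a jump of length zero, ascending $\ell$, and making another such jump. This path stays in $B(p_0,\ell)\subset Q$. By (\ref{path}), $f$ maps $S(p_0,\ell,0)$ into $S(f(p_0),\lambda\ell,O(\delta r))$. Lemma \ref{count} gives $\alpha\leq\lambda\alpha'+O(\delta)$.

The coarse inverse $g$ is defined on $B(f(p_0),r/(4K))$ and maps this ball into $B(p_0,r/3)\subset Q$. Hence $h\circ g=(h-c)/\lambda+O(\delta r)$ there. The same argument for $g$, with $\ell=r/(4K)$, gives $\alpha'\leq\alpha/\lambda+O(\delta)$. Flipping both spaces gives the second equation.
\end{proof}

\subsection{Proof of Theorem \ref{affine}}

Put $M=\lceil\delta^{-3}\rceil$, $J=\lceil(K+1)/\delta\rceil$ and $r_j=r/M^j$. Let $\lambda_j$ be the supremum of the speeds of all families in all sub-boxes of $Q$ of height $r_j$. Cutting a random line into $M$ pieces shows that $\lambda_j\leq\lambda_{j+1}$. If $A_0$ is large, then $C+\log r_j\leq r_j/M$ for $j\leq J+1$, and Lemma \ref{lower} gives
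\[ 1-\delta\leq\lambda_0\leq\lambda_1\leq\dots\leq\lambda_{J+1}\leq K+1. \]
So $\lambda_{j+1}\leq\lambda_j+\delta$ for some $1\leq j\leq J$. Write $\lambda=\lambda_{j+1}$. Some sub-box of height $r_j$ carries a family of speed at least $\lambda-2\delta$. By Lemma \ref{extremal}, $\varphi=\pm\lambda h+c+O(\delta r_j)$ on it.

Apply Lemma \ref{slope} to this sub-box, flipping $X'$ first if the sign is negative. Since $\alpha=\alpha'=1$, we obtain
\begin{align*}
\lambda&=1+O(\delta), & \lambda\beta'&=\beta+O(\delta) &&\text{for the plus sign,}\\
\lambda&=\beta+O(\delta), & \lambda\beta'&=1+O(\delta) &&\text{for the minus sign.}
\end{align*}
In both cases $\lambda_1\leq\lambda\leq1+O(\delta)\leq\lambda_0+O(\delta)$. Thus Lemma \ref{extremal} applies to $Q$ itself, with $\lambda_1$ for $\lambda$ and a fixed multiple of $\delta$ for $\delta$. This gives $\varphi=\pm h+c_Q+O(\delta r)$ on $Q$.

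Now apply Lemma \ref{slope} to $Q$. The plus sign gives $\beta=\beta'+O(\delta)$, and the minus sign gives $\beta,\beta'=1+O(\delta)$. When $\delta$ is small in terms of $K,X,X'$, these force $\beta=\beta'$ and $\beta=\beta'=1$ respectively. \qed

\section{Inside a large box}\label{inside}

We next reduce the error in Theorem \ref{affine} from a fraction of the height to a multiple of $C$.

\begin{theorem}\label{window}
Let $X,X'$ be normalized. There is $A=A(K,X,X')$ such that the following holds whenever $R\geq AC$. We have $\beta=\beta'$. After possibly flipping $X'$, which is needed only if $\beta=1$, there is a constant $c$ such that
\[ a(f(p),f(q))=a(p,q)+c+O(C),\qquad b(f(p),f(q))=b(p,q)+c+O(C) \]
for all $p,q\in B(o,R/A)$. In particular $\varphi=h+c+O(C)$ on this ball.
\end{theorem}

Put $L=R_1$. Choose the dyadic grids so that $o$ is a center of a box $Q=U\times V\times[-L/2,L/2]$. Then $B(o,L/3)\subset Q\subset B(o,R_1)$. Fix $\delta$ in Theorem \ref{affine} so small that any two points of a sub-box of height $r\geq A_0C$ satisfy
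\begin{equation}\label{tenth}
\bigl|\varphi(p)-\varphi(q)\mp(h(p)-h(q))\bigr|\leq\frac{r}{10K}.
\end{equation}
From now on $A_0$ is a constant. Theorem \ref{affine} gives $\beta=\beta'$. It also lets us assume, after the permitted flip, that $Q$ has the plus sign.

\subsection{Monotonicity}

\begin{lemma}\label{monotone}
Let $p$ and $q$ lie on one line of $Q$, with $h(p)\leq h(q)$. Then
\begin{gather*}
\varphi(q)-\varphi(p)\geq\tfrac12(h(q)-h(p))-O(C),\\
\la\xi(p),\xi(q)\ra\geq\varphi(p)-O(C),\qquad -\la\eta(p),\eta(q)\ra\leq\varphi(q)+O(C).
\end{gather*}
\end{lemma}

\begin{proof}
Each subsegment of length $A_0C$ is a line of a sub-box, and so has a sign. By (\ref{tenth}), two subsegments that overlap in at least half their length have the same sign. So the sign is constant along the line. Summing (\ref{tenth}) along the whole line and comparing with (\ref{tenth}) for $Q$ shows that this sign is positive. Summing from $p$ to $q$ gives the first inequality.

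Now apply Lemma \ref{chain} to the images of points at unit spacing from $p$ to $q$. By the first inequality, both sums are dominated by geometric series. They are at most $e^{-\varphi(p)+O(C)}$ and $e^{\beta\varphi(q)+O(C)}$ respectively.
\end{proof}

\subsection{Level sets}

Put $\psi(s)=\varphi(0,0,s)$. For $s\leq s'$ we have
\begin{equation}\label{psi}
\tfrac12(s'-s)-O(C)\leq\psi(s')-\psi(s)\leq K(s'-s)+C.
\end{equation}

\begin{lemma}\label{levels}
For all $p,q\in Q$,
\[ a(f(p),f(q))=\psi(a(p,q))+O(C),\qquad b(f(p),f(q))=\psi(b(p,q))+O(C). \]
\end{lemma}

\begin{proof}
For $x\in U$ let $\Xi(x)=\xi(x,y,L/2)$, which does not depend on $y\in V$. Let $\Lambda\geq A_0$ be a large constant. We claim that if $x_1,x_2\in U$ and $s=\la x_1,x_2\ra\leq L/2-\Lambda C$, then
\begin{equation}\label{fork}
\la\Xi(x_1),\Xi(x_2)\ra=\varphi(x_1,y,s)+O(C)\qquad\text{for every }y\in V.
\end{equation}
The points $(x_i,y,s)$ are at distance zero, so their images are within $C$. With Lemma \ref{monotone}, this gives the lower bound in (\ref{fork}).

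For the upper bound, put $p_i=(x_i,y,s+\Lambda C)$ and $\tau=\varphi(x_1,y,s)+\Lambda C$. By (\ref{tenth}) and Lemma \ref{monotone},
\[ |\varphi(p_i)-\tau|\leq D,\qquad b(f(p_1),f(p_2))\leq\tau+D,\qquad \la\xi(p_i),\Xi(x_i)\ra\geq\tau-D, \]
where $D=\Lambda C/(10K)+O(C)$ and the implied constant is independent of $\Lambda$. If $\la\Xi(x_1),\Xi(x_2)\ra\geq\tau$, then $d(f(p_1),f(p_2))\leq2D+O(1)$. But $d(p_1,p_2)=\Lambda C$, so this is impossible for large $\Lambda$. Fixing such a $\Lambda$ proves (\ref{fork}).

The left side of (\ref{fork}) does not involve $y$. Given $x_1$ and a height $s$, we can choose $x_2\in U$ with $\la x_1,x_2\ra=s+O(1)$. So $\varphi(x,y,s)$ is independent of $y$ up to $O(C)$. (Within $O(C)$ of the top this is immediate.) By symmetry it is also independent of $x$ up to $O(C)$. Thus $\varphi=\psi\circ h+O(C)$ on $Q$.

Let $p=(x,y,t)$ and $q=(x',y',t')$. By Lemma \ref{monotone},
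\[ a(f(p),f(q))=\min\{\psi(t),\psi(t'),\la\Xi(x),\Xi(x')\ra\}+O(C). \]
If $\la x,x'\ra\leq L/2-\Lambda C$, the last entry is $\psi(\la x,x'\ra)+O(C)$. Otherwise the top ends of the two lines are within $\Lambda C$, and the last entry is at least $\psi(L/2)-O(C)$. In both cases (\ref{psi}) gives the formula for $a$. The formula for $b$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{window}}

Put $\ell=L/(30K^2)$. Windows of points of $B(o,\ell)$ lie in $[-2\ell,2\ell]$. By Lemma \ref{levels} it suffices to show that $\psi(s)=s+c+O(C)$ on this interval. Fix $s$ in it, and put
\[ p_1=(0,0,2\ell),\qquad k=2\ell-s,\qquad k'=\max\{\psi(2\ell)-\psi(s),0\}. \]
The set $S(p_1,k,0)$ lies in $Q$. By Lemma \ref{levels}, $f$ maps it into $S(f(p_1),k',O(C))$. So $k\leq k'+O(C)$ by Lemma \ref{count}.

Conversely $k'\leq4K\ell+C$. Hence $g$ is defined on $S(f(p_1),k',0)$ and maps it into $B(o,6K^2\ell+O(C))\subset Q$. By Lemma \ref{levels} and the lower bound in (\ref{psi}), the image lies in $S(p_1,k,O(C))$. So $k'\leq k+O(C)$. Therefore $\psi(2\ell)-\psi(s)=2\ell-s+O(C)$, as required. \qed

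\section{Maps between boundaries}

It remains to find how much distortion is needed to compare $\Q_m$ with $\Q_{m'}$ over a given range of scales.

\subsection{An arithmetic obstruction}

\begin{lemma}\label{arithmetic}
Suppose that $m$ and $m'$ have no common power. Let $Z\subset\Q_m$ be a ball of radius $\varrho$, a power of $m$, and let $H\geq2$. Suppose that $\Phi:Z\to\Q_{m'}$ satisfies
\begin{equation}\label{bilip}
H^{-1}\max\{|x-x'|,1\}\leq\max\{|\Phi(x)-\Phi(x')|,1\}\leq H\max\{|x-x'|,1\}.
\end{equation}
Then $\log\varrho\leq H^{O(1)}$, with a constant depending only on $m$ and $m'$.
\end{lemma}

\begin{proof}
Consider the integers $k$ with $H\leq(m')^k\leq\varrho$. Let $\mathcal C_k$ be the partition of $\Q_{m'}$ into balls of radius $(m')^k$. Let $j(k)\geq0$ be the largest integer with $m^{j(k)}\leq(m')^k/H$.

By (\ref{bilip}), for $B\in\mathcal C_k$ the set $\Phi^{-1}(B)$ has diameter at most $H(m')^k$ and is a union of balls of radius $m^{j(k)}$. Let $N(B)$ be their number, so that $N(B)\leq mH^2$. Define a function $w_k$ on $\Q_{m'}$ by
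\[ w_k=\frac{\mu(\Phi^{-1}(B))}{\mu(B)}=N(B)\,\frac{m^{j(k)}}{(m')^k}\qquad\text{on }B\in\mathcal C_k. \]
Then $0\leq w_k\leq H$ and $\int w_k=\varrho$, so $\int w_k^2\leq H\varrho$. The function $w_{k+n}$ is the average of $w_k$ over the balls of $\mathcal C_{k+n}$. Hence
\begin{equation}\label{energy}
\int w_k^2-\int w_{k+n}^2=\int(w_k-w_{k+n})^2.
\end{equation}

Write $v_p$ for the $p$-adic valuation. The numbers $v_p(m)\log p/\log m$, indexed by the primes, sum to $1$, and so do those for $m'$. The two lists differ, because $\log m/\log m'$ is irrational. So there is a prime $p$ with
\[ \theta:=v_p(m')-v_p(m)\frac{\log m'}{\log m}>0. \]
Suppose that $w_k$ is a nonzero constant on some $B\in\mathcal C_{k+n}$. For a ball $B'\in\mathcal C_k$ inside $B$ we then have
\[ N(B)\,m^{j(k+n)-j(k)}=(m')^nN(B'). \]
Since $j(k+n)-j(k)\leq n\log m'/\log m+1$, this gives $v_p(N(B))\geq n\theta-v_p(m)$. But $1\leq N(B)\leq mH^2$. We can therefore fix $n=O(\log H)$ for which this never happens.

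With this $n$, the function $w_k$ takes at least two values on each $B\in\mathcal C_{k+n}$ with $N(B)>0$. Its values are integer multiples of a number greater than $1/(mH)$. So $|w_k-w_{k+n}|\geq1/(2mH)$ on at least one of the $(m')^n$ sub-balls of $B$. These balls $B$ have total measure at least $\varrho/H$. The quantity (\ref{energy}) is therefore at least
\[ \frac{\varrho}{H}\cdot\frac{1}{(m')^n(2mH)^2}\geq\varrho H^{-O(1)}. \]
Summing (\ref{energy}) over consecutive blocks of $n$ values of $k$ shows that there are at most $H^{O(1)}$ blocks. The range of $k$ has length at least $\log(\varrho/H)/\log m'-2$, and the lemma follows.
\end{proof}

\subsection{A matching construction}

\begin{lemma}\label{construct}
For any $m,m'\geq2$ there is a bijection $\Phi:\Q_m\to\Q_{m'}$ such that, for $x\neq x'$,
\[ \left|\log\frac{|\Phi(x)-\Phi(x')|}{|x-x'|}\right|=O\Bigl(\log\bigl(2+\bigl|\log|x-x'|\bigr|+\log^+|x|\bigr)\Bigr). \]
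\end{lemma}

\begin{proof}
We first construct such a bijection between any two nonempty compact open sets $U\subset\Q_m$ and $U'\subset\Q_{m'}$, with constants depending on $U$ and $U'$.

Let $\omega=\mu(U')/\mu(U)$ and $H=e^{|\log\omega|+1}$. Choose a power $r_0$ of $m$ so small that $U$ and $U'$ are unions of balls of any radius at most $r_0$. Let $r_{j+1}$ be the largest number not exceeding $r_j/(10H(j+1)^2)$ that is a power of $m'$ if $j$ is even, and of $m$ if $j$ is odd. Then $\varepsilon_j=r_{j+1}/r_j$ is comparable to $(j+1)^{-2}$, and $2H\sum\varepsilon_j<1$. Let $\mathcal B_j$ be the partition into balls of radius $r_j$ of $U$ if $j$ is even, and of $U'$ if $j$ is odd.

We define maps $\pi_j:\mathcal B_{j+1}\to\mathcal B_j$ such that $\pi_j\circ\pi_{j+1}$ sends each ball to the ball containing it. Let $\pi_0$ distribute $\mathcal B_1$ over $\mathcal B_0$ as evenly as possible. Given $\pi_j$ and $B\in\mathcal B_j$, let $\pi_{j+1}$ distribute the $r_j/r_{j+2}$ balls of $\mathcal B_{j+2}$ inside $B$ as evenly as possible over $\pi_j^{-1}(B)$.

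We must check that the sets $\pi_j^{-1}(B)$ are never empty. Put $w_j(B)=\varepsilon_j\,\#\pi_j^{-1}(B)$. An even distribution rounds each count by less than one. So
\[ |w_0(B)-\omega|\leq\varepsilon_0,\qquad \Bigl|w_{j+1}(B')-\frac1{w_j(B)}\Bigr|\leq\varepsilon_{j+1}\quad\text{when }\pi_j(B')=B. \]
By induction $|\log w_j|\leq|\log\omega|+2H\sum_{i\leq j}\varepsilon_i\leq\log H$. In particular $w_j>0$, and the construction continues.

A point $x\in U$ determines nested balls $B_{2i}\in\mathcal B_{2i}$. The balls $\pi_{2i+1}(B_{2i+2})$ are also nested, and they shrink to a point $\Phi(x)\in U'$. The same recipe starting from $U'$ gives the inverse map. For $i\geq1$,
\[ r_{2i+2}<|x-x'|\leq r_{2i}\quad\Longrightarrow\quad r_{2i+3}<|\Phi(x)-\Phi(x')|\leq r_{2i-1}. \]
The ratio of the two distances and its inverse are thus $O(i^6)$, while $i=O(1+|\log|x-x'||)$. If $|x-x'|>r_2$, then $|\Phi(x)-\Phi(x')|>r_3$, and the ratio is bounded above and below. This settles the compact case.

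In general put $T=\max\{m,m'\}$. Divide $\Q_m$ into $U_0=\{|x|\leq1\}$ and the nonempty annuli $U_i=\{T^{i-1}<|x|\leq T^i\}$, $i\geq1$. Divide $\Q_{m'}$ into sets $U_i'$ in the same way. After rescaling by powers of $m$ and $m'$ comparable to $T^{-i}$, only finitely many pairs $(U_i,U_i')$ occur. So we can map $U_i$ to $U_i'$ by the compact case, with uniform constants. The rescaling accounts for the term $\log^+|x|$. If $x\in U_i$ and $x'\in U_j$ with $j<i$, then both distances are comparable to $T^i$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\head{Upper bounds.} Suppose that $X$ and $X'$ are alike. After a flip if necessary, the pairing matches $E$ with $E'$ and $F$ with $F'$. Let
\[ f(x,y,t)=(\Phi(x),\Psi(y),t), \]
where each of $\Phi,\Psi$ is the identity of $\R$ or is given by Lemma \ref{construct}.

Let $R$ be large and let $p=(x,y,t)$, $q=(x',y',t')$ lie in $B(o,R)$. Then $|t|,|t'|,\log^+|x|\leq R$ and $\la x,x'\ra\geq-R-1$. If $\la x,x'\ra\leq3R$, then $\Phi$ changes this number by $O(\log R)$. If it exceeds $3R$, then $\la\Phi(x),\Phi(x')\ra\geq R$, and neither number affects the window. So $f$ changes $a(p,q)$ by $O(\log R)$, and likewise $b(p,q)$. Thus $f$ is a bijection with
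\[ d(f(p),f(q))=d(p,q)+O(\log(2+|p|+|q|)). \]
It is an $O(\log)$-equivalence, and $\Delta_K(R)=O(\log R)$.

Grouping digits in blocks of $k$ gives a bilipschitz bijection $\Q_m\to\Q_{m^k}$. So for commensurate spaces we can take $\Phi$ and $\Psi$ bilipschitz, and the error becomes $O(1)$. For arbitrary $X$ and $X'$, a constant map shows that $\Delta_K(R)=O(R)$.

\head{Lower bounds.} Let $f$ be a $(K,C)$-equivalence on $B(o,R)$. We may assume that $R/C$ exceeds a large constant, since otherwise both lower bounds hold. Theorem \ref{window} gives $\beta=\beta'$ and selects a pairing.

Put $\ell=R/A$ and apply that theorem to the points $(x,0,0)$ with $|x|\leq e^\ell$. The map $\Phi(x)=\xi(x,0,0)$ satisfies
\[ \min\{\la\Phi(x),\Phi(x')\ra-c,\,0\}=\min\{\la x,x'\ra,\,0\}+O(C). \]
After rescaling $E'$ by a factor comparable to $e^c$, this is (\ref{bilip}) with $H=e^{O(C)}$. In the same way we get a map satisfying (\ref{bilip}) from the ball of radius $e^{\beta\ell}$ in $F$ to $F'$.

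Suppose that one of these maps goes from $[-\varrho,\varrho]\subset\R$ to $\Q_{m'}$. Points at distance at most $1$ have images at distance at most $H$. By the ultrametric inequality, the whole image has diameter at most $H$. Then (\ref{bilip}) gives $\varrho\leq H^2$, so $R=O(C)$, which we have excluded.

Hence the pairing matches every real boundary of $X$ with a real boundary of $X'$. The same argument for the coarse inverse shows that $X'$ has no more real boundaries than $X$. So the pairing never matches $\R$ with an $m$-adic space, and the spaces are alike. This proves (iii).

If the spaces are not commensurate, the pairing matches some $\Q_m$ with $\Q_{m'}$, where $m$ and $m'$ have no common power. Lemma \ref{arithmetic} gives $\beta\ell\leq e^{O(C)}$, that is, $\log R=O(C)$. This proves (ii).

\head{Sublinear equivalences.} Let $f$ be an $O(u)$-equivalence with multiplicative constant $K_0$, and let $R$ be large. A point of $B(f(o),R/(4K_0))$ is within $O(u(R))$ of some $f(p)$. Since $u$ is sublinear, $p\in B(o,R)$. So $f$ restricts to a $(4K_0,O(u(R)))$-equivalence on $B(o,R)$, and $\Delta_{4K_0}(R)=O(u(R))$. The last assertion of the theorem now follows from (ii), (iii) and the maps constructed above. \qed

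\medskip

Corollaries \ref{groups} and \ref{graphs} follow from the models listed in section \ref{geometry}. After normalization, these are $X(\Q_m,\Q_m;1,1)$ for the lamplighter group, $X(\Q_n,\R;1,1)$ for $BS(1,n)$, $X(\R,\R;1,1)$ for Sol, and $X(\Q_m,\Q_n;1,\log n/\log m)$ for $DL(m,n)$.

\section{Comparison with Cayley graphs}

The following theorem applies to $DL(m,n)$ with $m\neq n$, and to $\mathrm{Sol}(\alpha,\beta)$ with $\alpha\neq\beta$.

\begin{theorem}\label{cayley}
Let $X$ be normalized with $\beta<1$, and let $K\geq1$. There is $c_0=c_0(K,X)>0$ such that every $(K,C)$-equivalence from a ball of radius $R$ in $X$ to a Cayley graph of a finitely generated group has $C\geq c_0R$. In particular $X$ is not $O(u)$-equivalent to a finitely generated group for any admissible $u$.
\end{theorem}

\begin{proof}
Let $f:B(o,R)\to\Gamma$ be such a map, with $f(o)=e$ and coarse inverse $g$. We may assume that $R/C$ is large. No constant below depends on $\Gamma$.

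For $\gamma\in\Gamma$ with $|\gamma|\leq R/(4K)$, define
\[ T_\gamma(p)=g(\gamma^{-1}f(p)). \]
This is a $(2K^2,O(C))$-equivalence from $B(o,R/(4K^2))$ to $X$, with coarse inverse $q\mapsto g(\gamma f(q))$. Theorem \ref{window} applies to it, and there is no flip because $\beta<1$.

Let $r$ be a small fixed multiple of $R$, and let $P=\{(x,0,r):|x|\leq1\}$. Each $p\in P$ has $W(o,p)=[0,r]$. Choose $D=O(C)$ so that the preimage under $g$ of each covering set in Lemma \ref{cover} has diameter at most $D$. Let $v$ be the number of elements in a ball of radius $D$ in $\Gamma$, and let $\Sigma$ be the $D$-neighborhood of $f(P)$. The set $P$ contains $e^{r-O(C)}$ points whose images are more than $2D$ apart. So
\[ \#\Sigma\geq e^{r-O(C)}v. \]

Let $\gamma\in\Sigma$ be within $D$ of $f(p)$, where $p\in P$. Then $T_\gamma(p)$ is within $O(C)$ of $o$. So the constant $c$ that Theorem \ref{window} attaches to $T_\gamma$ is $-r+O(C)$. It follows that $g(\gamma^{-1})=T_\gamma(o)$ has height $-r+O(C)$, and that its window with $o$ lies within $O(C)$ of $[-r,0]$. By Lemma \ref{cover}, all such points lie in $e^{\beta r+O(C)}$ covering sets. Hence
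\[ \#\Sigma^{-1}\leq e^{\beta r+O(C)}v. \]
Since $\#\Sigma=\#\Sigma^{-1}$, we get $(1-\beta)r=O(C)$, and so $R=O(C)$. The last assertion follows by restricting an $O(u)$-equivalence to large balls, as in the proof of Theorem \ref{main}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{chain}]
The window $W(p_i,p_{i+1})$ contains $t_i$ and has length at most $D$. So $|x_i-x_{i+1}|\leq e^{\alpha(D-t_i)}$ and $|y_i-y_{i+1}|\leq e^{\beta(D+t_i)}$. Now sum over $i$. For the last assertion, bound each sum by $N$ times its largest term and take logarithms.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
The first coordinate of $q$ lies in a fixed ball of radius $e^{-\alpha a}$, which meets $O(e^{\alpha(s-a)})$ cells of $E$ at height $s$. The second lies in a fixed ball of radius $e^{\beta b}$, which meets $O(e^{\beta(b-s)})$ cells of $F$ at height $s$. Two such points $q$ with the same pair of cells have their window in $[s-1,s+1]$.
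\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
Apply Lemma \ref{cover} with $O(D)$ values of $s$. This covers $S(p',\ell',D)$ by $e^{\alpha'\ell'+O(D)}$ sets of diameter $O(1)$. Their preimages cover $S(p,\ell,0)$ and have diameter $O(D)$. The first coordinates of the points of one preimage lie in a ball of measure at most $e^{-\alpha h(p)+O(D)}$. The first coordinates of all of $S(p,\ell,0)$ fill a ball of measure at least $e^{-\alpha h(p)+\alpha\ell-O(1)}$. Comparing measures gives the inequality.
\end{proof}

\begin{thebibliography}{EFW2}

\bibitem[C1]{C1} Y. Cornulier, \emph{Dimension of asymptotic cones of Lie groups}, J. Topol. 1 (2008).

\bibitem[C2]{C2} Y. Cornulier, \emph{Asymptotic cones of Lie groups and cone equivalences}, Illinois J. Math. 55 (2011).

\bibitem[C3]{C3} Y. Cornulier, \emph{On sublinear bilipschitz equivalence of groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019); arXiv:1702.06618.

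\bibitem[DL]{DL} R. Diestel and I. Leader, \emph{A conjecture concerning a limit of non-Cayley graphs}, J. Algebraic Combin. 14 (2001).

\bibitem[EFW1]{EFW1} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs}, Ann. of Math. 176 (2012).

\bibitem[EFW2]{EFW2} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. 177 (2013).

\bibitem[FM]{FM} B. Farb and L. Mosher, \emph{A rigidity theorem for the solvable Baumslag--Solitar groups}, with an appendix by D. Cooper, Invent. Math. 131 (1998).

\bibitem[F1]{F1} T. Ferragut, \emph{Geodesics and visual boundary of horospherical products}, arXiv:2009.04698.

\bibitem[F2]{F2} T. Ferragut, \emph{Geometric rigidity of quasi-isometries in horospherical products}, arXiv:2211.04093.

\bibitem[GP]{GP} I. Grayevsky and G. Pallier, \emph{Sublinear bilipschitz equivalence and the quasiisometric classification of solvable Lie groups}, arXiv:2410.05042.

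\bibitem[P]{P} G. Pallier, \emph{Sublinear quasiconformality and the large-scale geometry of Heintze groups}, Conform. Geom. Dyn. 24 (2020).

\bibitem[S]{S} V. Shchur, \emph{On the quantitative quasi-isometry problem: transport of Poincar\'e inequalities and different types of quasi-isometric distortion growth}, arXiv:1401.7315.

\bibitem[Xi]{Xi} L.-F. Xi, \emph{Quasi-Lipschitz equivalence of fractals}, Israel J. Math. 160 (2007).

\end{thebibliography}

\end{document}
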